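\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Horn}{\mathsf H}
\newcommand{\fA}{\mathfrak A}
\newcommand{\Esq}{E_{\mathrm{sq}}}
\numberwithin{equation}{section}

\title{The Horn Framework for Entanglement Hamiltonians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $\Delta>-1$, let $h_j$ be the bonds of the spin-$\frac12$ XXZ chain with
anisotropy $\Delta$. Baxter's corner transfer matrices predict that the ground
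state, restricted to a half-line, is an exact Gibbs state of the boost
Hamiltonian $\sum_{j\ge1}jh_j$. We prove this \emph{lattice
Bisognano--Wichmann theorem} for every $\Delta>-1$, including the critical
range. For the Heisenberg antiferromagnet, the entanglement Hamiltonian is
$4\sum_{j\ge1}j\,\mathbf S_j\cdot\mathbf S_{j+1}$.

The proof extends the Horn--channel program of Gay, Jeronimo, and Liu, which
trades a conditional entropy against a matrix affinity, to a variational
problem on a single bond. We solve that problem exactly. If $A,B$ are qubits
and $E,F$ are arbitrary systems, then every state satisfies the sharp inequality
\[
 S(A|E)+S(B|F)\ \ge\ \beta(\Delta)\bigl(e(\Delta)-\tr\rho_{AB}h\bigr),
\]
where $e(\Delta)$ is the Bethe ansatz energy and $\beta(\Delta)$ is the
predicted inverse temperature. Ground states attain equality on every bond,
and a weighted sum over the bonds is the Gibbs variational principle.

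The same framework identifies the squashed entanglement of a dephased Bell
pair with the asymptotic Delsarte bound. At phase error $\frac12-\frac1\pi$,
no extension attains it, even in infinite dimension.
\end{abstract}

\section{Introduction}

For $\Delta>-1$, the XXZ chain on $\mathbb Z$ has Hamiltonian $\sum_jh_j$, where
$h_j$ is the copy on sites $j,j+1$ of
\[
 h=\tfrac14\bigl(\sigma^x\otimes\sigma^x+\sigma^y\otimes\sigma^y
   +\Delta\,\sigma^z\otimes\sigma^z\bigr).
\]
The case $\Delta=1$ is the Heisenberg antiferromagnet. Restrict a ground state
to the sites $j\ge1$. The result is a mixed state, and minus its logarithm is
the \emph{entanglement Hamiltonian}. In relativistic field theory, Bisognano
and Wichmann proved that the corresponding operator generates Lorentz boosts
\cite{BW76}. A lattice has no Lorentz symmetry. Nevertheless, Baxter's corner
transfer matrices \cite{Bax76,Bax82} predict the exact formula
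\begin{equation}\label{eq:prediction}
 \rho_{[1,\infty)}\ \propto\ \exp\Bigl(-\beta\sum_{j\ge1}j\,h_j\Bigr)
\end{equation}
for a specific $\beta=\beta(\Delta)$ \cite{Tet82,IT87,PKL99}.

Formula \eqref{eq:prediction} underlies the standard computations of
entanglement spectra and the vertex-operator approach to correlation functions
\cite{PKL99,JM95}. Its derivation assumes that normalized corner transfer
matrices converge and commute on the infinite lattice. For $-1<\Delta\le1$
these matrices are not expected to be normalizable, and the linear profile is
mostly used as an ansatz and tested numerically \cite{GMCD18}. To our knowledge,
\eqref{eq:prediction} has been established only for chains of free particles;
see the survey \cite{DEFV22}. This leaves the following question.
\begin{center}
\emph{Is the half-chain ground state of the interacting XXZ chain\\
exactly a Gibbs state of the boost Hamiltonian?}
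\end{center}
We show that it is, for every $\Delta>-1$.

\subsection{The Horn program and the main results}

\paragraph{Horn pairs.}
Logarithms are natural, and $S(M)=-\tr M\ln M$. To bound binary codes,Gay, Jeronimo, and Liu \cite[Section~8]{GJL26} study pairs of positive
semidefinite matrices $K,L$ with $\tr(K+L)=1$, and the two quantities
\begin{equation}\label{eq:horn}
 \Phi(K,L)=S(K)+S(L)-S(K+L),\qquad \Gamma(K,L)=2\tr(K^{1/2}L^{1/2}).
\end{equation}
They minimize the entropy $\Phi$ subject to a lower bound on the affinity
$\Gamma$. Their key idea is to let $K$ and $L$ be noncommuting matrices of
growing size, since extra rows can lower the optimum.

\paragraph{Affinity as a bond energy.}
Write $S(A|E)=S(\rho_{AE})-S(\rho_E)$. Let $A$ be a qubit, and view
$\rho_{AE}^{1/2}$ as a unit vector in $AE\otimes BF$, where $BF$ is a mirror
copy of $AE$. Then $S(B|F)=S(A|E)$, and the fidelity of $AB$ with a maximally
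entangled pair is $\frac12\norm{\tr_A\rho_{AE}^{1/2}}_2^2$. For
$\rho_{AE}=K\oplus L$, these numbers are $\Phi$ and $\frac12(1+\Gamma)$.
So the affinity measures the energy of a bond between $A$ and $B$. We allow
off-diagonal blocks, arbitrary states, and an arbitrary bond.

\begin{definition}[Horn value]
For a Hermitian operator $k$ on a finite-dimensional space $A\otimes B$, put
\[
 \Horn(k)=\inf_{\rho_{ABEF}}\bigl\{S(A|E)+S(B|F)+\tr\rho_{AB}k\bigr\},
\]
where $E$ and $F$ range over systems of all finite dimensions.
\end{definition}

\paragraph{The main comparison.}
A chain supplies trial states, with $E$ and $F$ on the two sides of a bond.
Consequently $\Horn(\beta h)$ is at most $\beta$ times the ground-state energy
density. We prove that equality forces \eqref{eq:prediction}, and that equality
holds for the XXZ bond at the predicted $\beta$.

\subsection{Benchmark energies and the formal statement}

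Define $\beta=\beta(\Delta)$ and $e(\Delta)$ as follows, with $0<\gamma<\pi$
and $\lambda>0$:
\begin{equation}\label{eq:bethe}
\begin{array}{lll}
 \Delta=\cos\gamma: & \beta=\dfrac{4\gamma}{\sin\gamma}, &
 e=\dfrac\Delta4-\sin\gamma\displaystyle\int_0^\infty
   \frac{\sinh((\pi-\gamma)s)}{\sinh(\pi s)\cosh(\gamma s)}\,ds,\\[4mm]
 \Delta=1: & \beta=4, & e=\dfrac14-\ln2,\\[3mm]
 \Delta=\cosh\lambda: & \beta=\dfrac{4\lambda}{\sinh\lambda}, &
 e=\dfrac\Delta4-\sinh\lambda\Bigl(\dfrac12+\displaystyle\sum_{n\ge1}
   \frac2{1+e^{2n\lambda}}\Bigr).
\end{array}
\end{equation}
We use one result from the Bethe ansatz.

\begin{theorem}[Yang--Yang \cite{YY66}; see \cite{Koz18} for a complete proof]
\label{thm:YY}
For $\Delta>-1$, the lowest energy per site of the XXZ ring of even length
tends to $e(\Delta)$ as the length tends to infinity.
\end{theorem}

For any nearest-neighbor chain, a \emph{periodic ground state} is a state of
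the infinite chain that is invariant under translation by some $p\ge1$ and
whose mean energy per bond equals the ground-state energy density. Such states
exist: take limits of translation-averaged ground states of rings. For
$\Delta>1$ the definition also covers N\'eel-ordered ground states.

Let $\fA$ be the quasi-local $C^*$-algebra of the sites $j\ge1$, and put
\[
 K_N=\sum_{j=1}^Nj\,h_j,\qquad
 \tau_t(x)=\lim_{N\to\infty}e^{itK_N}xe^{-itK_N}\quad(x\in\fA).
\]
The limit exists and defines the \emph{boost dynamics}
(Appendix~\ref{app:dynamics}). For a state $\varphi$ on $\fA$, let
$S_\varphi[a,b]$ be its entropy on the sites $a,\dots,b$, and put
\[
 S_N(\varphi)=\lim_{n\to\infty}\bigl(S_\varphi[1,n]-S_\varphi[N+1,n]\bigr).
\]
This conditional entropy exists by strong subadditivity.

\begin{theorem}[The Lattice Bisognano--Wichmann Theorem]\label{thm:main}
Let $\Delta>-1$ and $\beta=\beta(\Delta)$. Let $\omega$ be the restriction to
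$\fA$ of a periodic ground state of the XXZ chain.
\begin{enumerate}[label=(\roman*)]
\item For every $N$ and every state $\varphi$ that agrees with $\omega$ on the
sites $j>N$,
\[
 \beta\,\omega(K_N)-S_N(\omega)\le\beta\,\varphi(K_N)-S_N(\varphi).
\]
\item The state $\omega$ is a KMS state for $\tau$ at inverse temperature
$\beta$. Hence its GNS vector is separating for $\pi_\omega(\fA)''$, and its
modular group acts by $\pi_\omega(x)\mapsto\pi_\omega(\tau_{-\beta t}(x))$.
\end{enumerate}
\end{theorem}

Part (i) is the Gibbs variational principle for \eqref{eq:prediction}. Part
(ii) is the form in which Bisognano and Wichmann stated their theorem. Neither
part requires the half-chain to have a density matrix. Both rest on the exact
solution of the Horn program.

\begin{theorem}[The Horn Value of the XXZ Bond]\label{thm:horn}
For every $\Delta>-1$, one has $\Horn(\beta(\Delta)h)=\beta(\Delta)e(\Delta)$.
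\end{theorem}

For example, the case $\Delta=1$ gives, for every state of a qubit $A$ and a
system $E$,
\[
 S(A|E)\ \ge\ \norm{\tr_A\rho_{AE}^{1/2}}_2^2-2\ln2.
\]
This is a tradeoff of the type \eqref{eq:horn}, with the off-diagonal blocks
restored.

\paragraph{A second application.}
The squashed entanglement \cite{CW04} is
$\Esq(\rho_{AB})=\frac12\inf I(A;B|E)$, over all extensions of $\rho_{AB}$.
Let $\rho_\delta$ be the mixture of the Bell states
$(|00\rangle\pm|11\rangle)/\sqrt2$ with weights $1-\delta$ and $\delta$. Let
$R_D(\delta)$ be the asymptotic rate, in bits, of Delsarte's linear program for
binary codes of relative distance $\delta$. Salmon \cite{Sal26b} evaluated
$R_D$ in terms of complete elliptic integrals.

\begin{theorem}\label{thm:squashed}
For $0<\delta<1/2$, one has $\Esq(\rho_\delta)=R_D(\delta)\ln2$. At
$\delta=\frac12-\frac1\pi$ the value is $\frac12\ln2$, and no extension attains
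it, whether $E$ is finite- or infinite-dimensional.
\end{theorem}

\subsection{Historical context and related work}

\paragraph{Corner transfer matrices.}
The form of \eqref{eq:prediction} and the value of $\beta$ are predictions from
the literature; our contribution is their proof. Tetel'man identified the
generator of Baxter's matrices as a lattice boost \cite{Tet82}, and Peschel,
Kaulke, and Legeza related it to reduced density matrices \cite{PKL99}. Our
certificate is the six-vertex $R$-matrix, normalized by the solution of the
inversion relations of Stroganov and Baxter \cite{Str79,Bax82}. The inversion
method assumes that a free energy is analytic in a strip. Here the
normalization is an explicit function, and no such assumption is needed.

\paragraph{Entropy inequalities.}
Complex interpolation is a standard route to entropy inequalities
\cite{SBT17}. The boundary estimate in Theorem~\ref{thm:certificate}
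generalizes an estimate for the swap operator that underlies the operator weak
monotonicity of Lin, Kim, and Hsieh \cite{LKH23}. Entropy constraints were used
to bound ground-state energies in \cite{PH11,FFS24}. Lin and McGreevy proposed
that conformal ground states are critical points of a four-entropy function
\cite{LM23}. The passage from a local variational principle to the KMS
condition is due to Sewell \cite{Sew77}; we include the argument because our
couplings are unbounded.

\paragraph{Horn pairs and squashed entanglement.}
The program \eqref{eq:horn} builds on the channel criterion of Alrabiah and
Guruswami \cite{AG26}. Salmon determined its limit through Delsarte's program,
first at half rate by a Dirichlet problem on a half-disk \cite{Sal26a}, and
then at every distance \cite{Sal26b}. The value in
Theorem~\ref{thm:squashed} follows from his results and a short reduction.
Ahmed and Smith \cite{AS26} found a state with no optimal
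\emph{finite-dimensional} extension. Theorem~\ref{thm:squashed} also excludes
infinite-dimensional ones.

\subsection{Proof overview}

\begin{enumerate}[label=(\roman*)]
\item We bound Horn values by analytic families of bond operators. A family
must be contractive on one edge of a strip and have small operator Schmidt
coefficients on the other.
\item The normalized $R$-matrix is such a family. Its derivative at the origin
is a multiple of $h-e(\Delta)$.
\item Every state then has a nonnegative defect on each bond. In a periodic
ground state the defects sum to zero over a period, so all of them vanish.
\item Weighting the $j$th defect by $j$ gives the free energy of $K_N$. The
ground state therefore minimizes this free energy, and the KMS condition follows.
\end{enumerate}

\paragraph{Scope and terminology.}
The results concern the infinite XXZ chain in zero field, with a single cut.
We do not compute the entanglement spectrum, and we do not treat finite
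intervals or the XYZ chain. Inner products are antilinear in the first argument.

\paragraph{Organization.}
Section~\ref{sec:general} proves the abstract bound, and Section~\ref{sec:xxz}
constructs the XXZ certificate. Section~\ref{sec:transfer} proves
Theorems~\ref{thm:main} and~\ref{thm:horn}, and Section~\ref{sec:squashed}
proves Theorem~\ref{thm:squashed}. The appendices contain the scalar integrals
and the construction of $\tau$.

\section{A crossing-certificate theorem for Horn values}\label{sec:general}

In this section $A,B$ are finite-dimensional and $E,F$ are separable Hilbert
spaces. In infinite dimension, $S(A|E)$ means $-D(\rho_{AE}\|1_A\otimes\rho_E)$.
Infinite dimension is needed only in Section~\ref{sec:squashed}.

Every operator $T$ on $A\otimes B$ has a Schmidt decomposition
$T=\sum_\alpha t_\alpha\,a_\alpha\otimes b_\alpha$, in which $(a_\alpha)$ and
$(b_\alpha)$ are orthonormal for the Hilbert--Schmidt inner product. Put
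$\norm T_\times=\max_\alpha|t_\alpha|$.

\begin{definition}
A \emph{crossing certificate} is a function $z\mapsto T(z)$, with values in the
operators on $A\otimes B$, that is holomorphic near the strip $0\le\Re z\le1$
and bounded on it, such that $T(0)=\Pi$ is an orthogonal projection and
\[
 \norm{T(iy)}\le1,\qquad \norm{T(1+iy)}_\times\le1\qquad(y\in\mathbb R).
\]
\end{definition}

\begin{lemma}\label{lem:powers}
Let $\psi$ be a unit vector in $A\otimes E\otimes G$, where $G$ is any Hilbert
space. There is a bounded continuous vector-valued function $u$ on
$|\Re z|\le1$, holomorphic in the interior, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $u(0)=\psi$ and $\ip\psi{u'(0)}=-\frac12S(A|E)$.
\item The function $y\mapsto u(iy)$ is almost periodic, and $\norm{u(iy)}=1$.
\item If $\Re z=1$, then $u(z)=X\psi$ for a bounded operator $X$ on
$A\otimes E$ with $\tr_A(XX^*)\le1_E$.
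\end{enumerate}
\end{lemma}

\begin{proof}
The function is $u(z)=\rho_E^{-z/2}\rho_{AE}^{z/2}\psi$, with powers taken on
supports. To make this precise, write $\rho_{AE}=\sum_ip_iP_i$ and
$\rho_E=\sum_jq_jQ_j$ with nonzero eigenvalues, and put
\[
 \psi_{ij}=Q_jP_i\psi,\qquad \nu_{ij}=p_i\tr(P_iQ_j),\qquad s_{ij}=\ln(p_i/q_j).
\]
Here $Q_j$ acts as the identity on $A$. Since $\rho_{AE}$ commutes with $P_i$,
\[
 \ip{\psi_{ij}}{\psi_{i'j'}}
 =\delta_{jj'}\tr(P_iQ_jP_{i'}\rho_{AE})=\delta_{ii'}\delta_{jj'}\nu_{ij}.
\]
So the $\psi_{ij}$ are orthogonal, and they sum to $\psi$. Define
$u(z)=\sum_{i,j}e^{zs_{ij}/2}\psi_{ij}$.

Fix $z$ with $\Re z=1$. Let $w$ be a finite combination of eigenvectors of
$\rho_E$, put $w'=\rho_E^{-\bar z/2}w$, and set
$X^*(|a\rangle\otimes w)=\rho_{AE}^{\bar z/2}(|a\rangle\otimes w')$.
Summing over an orthonormal basis of $A$ gives
\[
 \sum_a\norm{X^*(|a\rangle\otimes w)}^2=\ip{w'}{\rho_Ew'}\le\norm w^2.
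\]
Hence $X^*$ extends to a bounded operator, and $\tr_A(XX^*)\le1_E$. Moreover
$Q_jXP_i=e^{zs_{ij}/2}Q_jP_i$, so $X\psi=u(z)$. This proves (c), and it shows
that $\sum\nu_{ij}e^{s_{ij}}<\infty$. Also
$\sum\nu_{ij}e^{-s_{ij}}=\sum q_j\tr(P_iQ_j)\le\dim A$.

The series for $u$ therefore converges uniformly on $|\Re z|\le1$. This gives
boundedness, continuity, holomorphy, and (b). Finally,
$\ip\psi{u'(0)}=\frac12\sum\nu_{ij}s_{ij}=\frac12D(\rho_{AE}\|1_A\otimes\rho_E)$.
\end{proof}

\begin{theorem}[Crossing-Certificate Bound]\label{thm:certificate}
Let $T$ be a crossing certificate. Every state $\rho_{ABEF}$ whose $AB$
marginal is supported on $\Pi$ satisfies
\begin{equation}\label{eq:certificate}
 S(A|E)+S(B|F)\ \ge\ 2\Re\tr\rho_{AB}T'(0).
\end{equation}
If equality holds, then $\tr\rho_{AB}T(iy_n)\to1$ along some sequence
$y_n\to\infty$.
\end{theorem}

\begin{proof}
Let $\psi$ purify the state. Apply Lemma~\ref{lem:powers} to $(A,E)$ and to
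$(B,F)$, and call the resulting functions $u$ and $v$. Put
\[
 f(z)=\ip{v(\bar z)}{T(z)u(z)}.
\]
This function is bounded and continuous on $0\le\Re z\le1$. It is holomorphic
in the interior and near $0$. By part (b), $|f(iy)|\le1$.

Now let $\Re z=1$. Write $u(z)=X\psi$ and $v(\bar z)=Y\psi$ as in part (c),
and take a Schmidt decomposition of $T(z)$. The operator $a_\alpha X$ acts on
$AE$ and the operator $Y^*b_\alpha$ acts on $BF$, so they commute. Thus
\[
 f(z)=\sum_\alpha t_\alpha\ip\psi{(a_\alpha X)(Y^*b_\alpha)\psi}
     =\sum_\alpha t_\alpha\ip{X^*a_\alpha^*\psi}{Y^*b_\alpha\psi}.
\]
For a full orthonormal basis of operators on $A$, one has
$\sum_\alpha a_\alpha Wa_\alpha^*=1_A\otimes\tr_AW$. Taking $W=XX^*\ge0$ gives
\[
 \sum_\alpha\norm{X^*a_\alpha^*\psi}^2
 \le\ip\psi{\tr_A(XX^*)\psi}\le1.
\]
The family $(b_\alpha^*)$ is also orthonormal, so likewise
$\sum_\alpha\norm{Y^*b_\alpha\psi}^2\le1$. Cauchy--Schwarz now yields
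$|f(z)|\le\norm{T(z)}_\times\le1$.

By the three-lines theorem, $|f|\le1$ on the strip. Since $\Pi\psi=\psi$, we
have $f(0)=1$, and therefore $\Re f'(0)\le0$. Part (a) gives
\[
 f'(0)=\tr\rho_{AB}T'(0)-\tfrac12S(A|E)-\tfrac12S(B|F),
\]
which proves \eqref{eq:certificate}.

In the case of equality, the nonnegative harmonic function $1-\Re f$ and its
normal derivative both vanish at $0$. Hopf's lemma forces $f\equiv1$. The
function $y\mapsto(u(iy),v(-iy))$ is almost periodic, so it tends to
$(\psi,\psi)$ along some sequence $y_n\to\infty$. As $\norm{T(iy_n)}\le1$ and
$f(iy_n)=1$, we conclude that $\ip\psi{T(iy_n)\psi}\to1$.
\end{proof}

\section{The six-vertex certificate}\label{sec:xxz}

Define an entire function $[z]$ and a positive measure $\mu$ on $(0,\infty)$ by
\[
\begin{array}{lll}
 \Delta=\cos\gamma: & [z]=\dfrac{\sin\gamma z}{\sin\gamma}, &
   d\mu=\dfrac{\cosh((\pi/\gamma-2)x)}{x\sinh(\pi x/\gamma)}\,dx,\\[4mm]
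 \Delta=1: & [z]=z, & d\mu=\dfrac{e^{-2x}}x\,dx,\\[3mm]
 \Delta=\cosh\lambda: & [z]=\dfrac{\sinh\lambda z}{\sinh\lambda}, &
   \mu=\displaystyle\sum_{n\ge1}\frac{e^{-2n\lambda}}n\,\delta_{n\lambda}.
\end{array}
\]
In each case $[0]=0$ and $[1]=1$, and the derivatives of $[z]$ at these two
points are $\beta/4$ and $\beta\Delta/4$. For real $y$, the number $[iy]$ is
purely imaginary, and
\[
 m(y)^2:=1+|[iy]|^2=|[1\pm iy]|^2.
\]
Also $|[\theta+iy]|\le Cm(y)$ for $0\le\theta\le1$, with $C$ depending only on
$\Delta$. Appendix~\ref{app:integrals} verifies the two identities
\begin{equation}\label{eq:integrals}
 \ln m(y)=\int(1-\cos2xy)\,d\mu(x),\qquad
 e(\Delta)=-\frac\Delta4-\frac4\beta\int x\tanh x\,d\mu(x).
\end{equation}

\begin{lemma}\label{lem:kappa}
The function
\[
 \kappa(z)=\exp\int\Bigl(1-\frac{\cosh(x(1-2z))}{\cosh x}\Bigr)d\mu(x)
\]
is holomorphic and nonzero near the strip. It satisfies $\kappa(0)=1$,
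\[
 |\kappa(iy)|=|\kappa(1+iy)|=m(y),\qquad
 \kappa'(0)=2\int x\tanh x\,d\mu(x),
\]
and $|\kappa(\theta+iy)|\ge c_0\,m(y)$ for $0\le\theta\le1$, where $c_0>0$.
\end{lemma}

\begin{proof}
The measure $\mu$ has an exponentially small tail, and $x^2$ is
$\mu$-integrable near $0$. The integrand is $O(x^2)$ near $0$. So the integral
converges locally uniformly near the strip, and we may differentiate it.

At $z=\theta+iy$, the real part of the integrand is $1-w\cos2xy$, where
$w=\cosh(x(1-2\theta))/\cosh x$ lies in $[1/\cosh x,1]$. For $\theta\in\{0,1\}$
we have $w=1$, and \eqref{eq:integrals} gives the boundary values. In general,
\[
 1-w\cos2xy\ \ge\ (1-\cos2xy)-(1-1/\cosh x),
\]
and the last bracket is $\mu$-integrable. This gives the lower bound.
\end{proof}

The six-vertex $R$-matrix, in the sign convention suited to $h$, is
\[
 R(z)=\frac{[1-z]+1}2\,1\otimes1+\frac{[1-z]-1}2\,\sigma^z\otimes\sigma^z
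 -\frac{[z]}2\bigl(\sigma^x\otimes\sigma^x+\sigma^y\otimes\sigma^y\bigr).
\]

\begin{proposition}\label{prop:xxz}
The function $T=R/\kappa$ is a crossing certificate with $\Pi=1$, and
$2T'(0)=\beta(e(\Delta)-h)$. Consequently $\Horn(\beta h)\ge\beta e(\Delta)$.
\end{proposition}

\begin{proof}
Clearly $R(0)=1$. The matrix $R(z)$ is diagonal in the Bell basis, with
eigenvalues $[1-z]$, $[1-z]$, and $1\pm[z]$. At $z=iy$, all four have modulus
$m(y)$.

The identity and the Pauli matrices, divided by $\sqrt2$, are orthonormal. So
the Schmidt coefficients of $R(z)$ are $[1-z]\pm1$, $-[z]$, and $-[z]$. At
$z=1+iy$, the number $[1-z]$ is imaginary, and all four again have modulus $m(y)$.

Lemma~\ref{lem:kappa} now gives both boundary conditions and the boundedness
of $T$. Differentiating at $0$,
\[
 2R'(0)=-\frac{\beta\Delta}4(1+\sigma^z\otimes\sigma^z)
 -\frac\beta4(\sigma^x\otimes\sigma^x+\sigma^y\otimes\sigma^y)
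 =-\beta\Bigl(h+\frac\Delta4\Bigr).
\]
By \eqref{eq:integrals}, $2\kappa'(0)=-\beta(e(\Delta)+\Delta/4)$. Hence
$2T'(0)=2R'(0)-2\kappa'(0)=\beta(e(\Delta)-h)$. The last assertion is
Theorem~\ref{thm:certificate}.
\end{proof}

\section{From a sharp Horn value to the entanglement Hamiltonian}
\label{sec:transfer}

This section uses no integrability. Let $h$ be any Hermitian operator on
$\mathbb C^d\otimes\mathbb C^d$, let $e$ be the ground-state energy density of
its chain, and fix $\beta>0$. Define $K_N$, $\tau$, and $S_N$ as before.

\subsection{Bond defects}

For a state $\varphi$ on $\fA$ and $j\ge1$, put
\begin{align*}
 s_j(\varphi)&=\lim_{n\to\infty}\bigl(S_\varphi[j,n]-S_\varphi[j+1,n]\bigr),\\
 D_j(\varphi)&=s_{j+1}(\varphi)-s_j(\varphi)+\beta\varphi(h_j)-\Horn(\beta h).
\end{align*}
The limit is monotone by strong subadditivity, and $|s_j|\le\ln d$.

\begin{lemma}\label{lem:defect}
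Every state satisfies $D_j(\varphi)\ge0$ for all $j$. Moreover
$\Horn(\beta h)\le\beta e$. If equality holds, then the restriction $\omega$ of
any periodic ground state satisfies $D_j(\omega)=0$ for all $j$.
\end{lemma}

\begin{proof}
Let $A$ be site $j$, let $B$ be site $j+1$, and let $F$ consist of the sites
$j+2,\dots,n$. Let $E$ purify the marginal of $\varphi$ on $ABF$. Then
$S(A|E)=-S(A|BF)$, so the definition of the Horn value gives
\[
 S(B|F)-S(A|BF)+\beta\varphi(h_j)\ge\Horn(\beta h).
\]
Letting $n\to\infty$ proves $D_j(\varphi)\ge0$. If $\omega$ has period $p$,
then $s_{j+p}(\omega)=s_j(\omega)$. The entropies telescope, and
\[
 \sum_{j=i+1}^{i+p}D_j(\omega)=p\bigl(\beta e-\Horn(\beta h)\bigr)
 \qquad(i\ge0).
\]
Both remaining claims follow, because every summand is nonnegative.
\end{proof}

\subsection{The transfer theorem}

\begin{theorem}\label{thm:transfer}
If $\Horn(\beta h)=\beta e$, then conclusions (i) and (ii) of
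Theorem~\ref{thm:main} hold for every periodic ground state of the chain with
bond $h$.
\end{theorem}

\begin{proof}
\emph{Step 1: the variational principle.}
The chain rule gives $S_N(\varphi)=\sum_{j\le N}s_j(\varphi)$. Summation by
parts gives $\sum_{j\le N}j(s_{j+1}-s_j)=Ns_{N+1}-\sum_{j\le N}s_j$. Hence
\begin{equation}\label{eq:free-energy}
 \beta\varphi(K_N)-S_N(\varphi)
 =\sum_{j=1}^Nj\,D_j(\varphi)-Ns_{N+1}(\varphi)+\frac{N(N+1)}2\,\beta e.
\end{equation}
The term $s_{N+1}(\varphi)$ depends only on the sites $j>N$. The first sum is
nonnegative for $\varphi$ and zero for $\omega$, by Lemma~\ref{lem:defect}.
This proves (i).

\smallskip\noindent
\emph{Step 2: stationarity.}
Let $y=y^*$ be supported on $[1,N]$. Conjugating $\omega$ by $e^{ity}$ changes
neither $S_N$ nor the restriction to the sites $j>N$. By (i), the expectation
of $K_N$ is minimal at $t=0$. Therefore $\omega([K_N,y])=0$.

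\smallskip\noindent
\emph{Step 3: entropy production.}
Let $x$ be supported on $[1,N]$. Put
$\mathcal L(y)=x^*yx-\frac12(x^*xy+yx^*x)$ and
$\varphi_t=\omega\circ e^{t\mathcal L}$ for $t\ge0$. These states agree with
$\omega$ on the sites $j>N$. Put $\ell(a,b)=a\ln(a/b)$, with $\ell(0,b)=0$ and
with $\ell(a,0)=\infty$ for $a>0$. This function is lower semicontinuous and
satisfies $\ell(a,b)\ge a-b$.

Fix $n>N$, and suppose first that $\omega$ is faithful on $[1,n]$. Then so is
$\varphi_t$. In an eigenbasis of its density matrix, with eigenvalues $p_k$,
the log-sum inequality gives
\[
 \frac d{dt}S_{\varphi_t}[1,n]=\sum_{k,l}|x_{kl}|^2\,p_l\ln\frac{p_l}{p_k}
 \ \ge\ \ell\bigl(\varphi_t(x^*x),\varphi_t(xx^*)\bigr).
\]
Integrate in $t$. The integrated inequality extends to general $\omega$, by
mixing with the normalized trace and applying Fatou's lemma. The entropy on
$[N+1,n]$ does not depend on $t$, so letting $n\to\infty$ and using (i) gives
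\[
 \beta\bigl(\varphi_t(K_N)-\omega(K_N)\bigr)\ge S_N(\varphi_t)-S_N(\omega)
 \ge\int_0^t\ell\bigl(\varphi_r(x^*x),\varphi_r(xx^*)\bigr)\,dr.
\]
Divide by $t$ and let $t\downarrow0$. Step~2, applied to $y=x^*x$, shows that
$\omega(\mathcal L(K_N))=\omega(x^*[K_N,x])$. We obtain
\begin{equation}\label{eq:balance}
 \beta\,\omega\bigl(x^*[K_N,x]\bigr)\ \ge\ \ell\bigl(\omega(x^*x),\omega(xx^*)\bigr).
\end{equation}

\smallskip\noindent
\emph{Step 4: the KMS condition.}
By Lemma~\ref{lem:dynamics}, the local operators form a core for the generator
$\partial$ of $\tau$, and $\partial x=i[K_N,x]$. Lower semicontinuity extends
\eqref{eq:balance} to
\[
 -i\beta\,\omega(x^*\partial x)\ge\ell\bigl(\omega(x^*x),\omega(xx^*)\bigr)
 \qquad\text{for all $x$ in the domain of $\partial$}.
\]
By the Roepstorff--Araki--Sewell theorem \cite[Theorem~5.3.15]{BR}, this
inequality is equivalent to the $(\tau,\beta)$-KMS condition. The statements
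about the GNS vector and the modular group hold for every KMS state
\cite[Corollary~5.3.9 and Theorem~5.3.10]{BR}.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:horn}]
For the XXZ bond, Theorem~\ref{thm:YY} gives $e=e(\Delta)$.
Proposition~\ref{prop:xxz} and Lemma~\ref{lem:defect} give the two inequalities
between $\Horn(\beta h)$ and $\beta e$. This proves Theorem~\ref{thm:horn}, and
Theorem~\ref{thm:transfer} then gives Theorem~\ref{thm:main}.
\end{proof}

\section{The squashed entanglement of a dephased Bell pair}\label{sec:squashed}

Put $c=1-2\delta$, and let $\kappa_\infty(\delta)$ be the infimum of
$\Phi(K,L)$ over Horn pairs of all sizes with $\Gamma(K,L)\ge c$. This is the
limit of the hierarchy in \cite[Theorem~8.3]{GJL26}. We use Salmon's theorem
that $\kappa_\infty(\delta)=R_D(\delta)\ln2$ for $0<\delta<1/2$, and that
$R_D(\frac12-\frac1\pi)=\frac12$; see \cite[Theorems~1.1 and~2.20]{Sal26a} and
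\cite[Theorem~1.1 and Remark~1.2]{Sal26b}.

Every purified extension of $\rho_\delta$ has the form
$\psi=|00\rangle\otimes M_0+|11\rangle\otimes M_1$. We view $M_0,M_1\in E\otimes F$
as Hilbert--Schmidt operators. They satisfy $\norm{M_x}_2^2=\frac12$ and
$2\tr(M_0^*M_1)=c$. Duality of conditional entropy and the symmetry between
$A$ and $B$ give
\begin{equation}\label{eq:cmi}
 I(A;B|E)=S(A|E)+S(A|F)=S(A|E)+S(B|F).
\end{equation}
This also holds for infinite-dimensional $E$, and allowing such $E$ does not
change the infimum \cite{Shi16}.

\begin{proposition}\label{prop:reduction}
For $0<\delta<1/2$, one has $\Esq(\rho_\delta)=\kappa_\infty(\delta)$.
\end{proposition}

\begin{proof}
Both $\Phi$ and $\Gamma$ are homogeneous of degree one and additive over direct
sums. Take a finite-dimensional extension, and put $K_x=M_xM_x^*$ and
$K_x'=M_x^*M_x$. By \eqref{eq:cmi},
$I(A;B|E)=\Phi(K_0,K_1)+\Phi(K_0',K_1')$. Write singular value decompositions
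$M_0=\sum_ir_iu_iv_i^*$ and $M_1=\sum_jr_j'u_j'v_j'^*$. Cauchy--Schwarz gives
\[
 c=2\sum_{i,j}r_ir_j'\ip{u_i}{u_j'}\ip{v_j'}{v_i}
 \le\sqrt{\Gamma(K_0,K_1)\,\Gamma(K_0',K_1')}.
\]
So the Horn pair $\frac12(K_0\oplus K_0',K_1\oplus K_1')$ has affinity at least
$c$ and entropy $\frac12I(A;B|E)$. Thus $\Esq\ge\kappa_\infty$.

Conversely, let $(K,L)$ be a Horn pair with $\Gamma\ge c$. Passing to
$\frac12(K\oplus L,L\oplus K)$ makes both traces $\frac12$ and preserves $\Phi$
and $\Gamma$. Next take a weighted direct sum with the pair
$\frac12(|0\rangle\langle0|,|1\rangle\langle1|)$, for which $\Phi=\Gamma=0$.
This makes $\Gamma=c$, and it does not increase $\Phi$ because $\Phi\ge0$. Now
$M_0=K^{1/2}$ and $M_1=L^{1/2}$ define an extension with $\frac12I(A;B|E)=\Phi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:squashed}]
The formula follows from Proposition~\ref{prop:reduction} and Salmon's theorem.
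For non-attainment, let $\kappa$ be the function of Lemma~\ref{lem:kappa} at
$\gamma=\pi/4$. Then $m(y)^2=\cosh(\pi y/2)$, and the substitution $x=\pi s/4$ gives
\[
 \kappa'(0)=\frac\pi2\int_0^\infty\frac{ds}{4\cosh^2(\pi s/4)}=\frac12.
\]
Put $\Pi=|00\rangle\langle00|+|11\rangle\langle11|$ and
$V=|00\rangle\langle11|+|11\rangle\langle00|$, and define
\[
 T(z)=\frac{2^{z/2}}{\kappa(z)}\Bigl(\cos\frac{\pi z}4\,\Pi+\sin\frac{\pi z}4\,V\Bigr).
\]
The operator in parentheses has norm $m(y)$ at $z=iy$. Its Schmidt
coefficients are $\cos(\pi z/4)$ and $\sin(\pi z/4)$, each twice, and at
$z=1+iy$ they have modulus $m(y)/\sqrt2$. By Lemma~\ref{lem:kappa}, $T$ is
bounded on the strip, so it is a crossing certificate. Its derivative is
$T'(0)=\frac12(\ln2-1)\Pi+\frac\pi4V$.

By Theorem~\ref{thm:certificate} and \eqref{eq:cmi}, every extension satisfies
\[
 I(A;B|E)\ge\ln2-1+\frac\pi2\,c.
\]
At $\delta=\frac12-\frac1\pi$ we have $c=2/\pi$, and the right side equals
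$\ln2=2\Esq(\rho_\delta)$. An optimal extension would therefore give equality in
\eqref{eq:certificate}, and $\tr\rho_\delta T(iy_n)\to1$ along some
$y_n\to\infty$. This is impossible, because
\[
 |\tr\rho_\delta T(iy)|^2
 =\frac{\cosh^2(\pi y/4)+c^2\sinh^2(\pi y/4)}{\cosh(\pi y/2)}
 \longrightarrow\frac{1+c^2}2<1.\qedhere
\]
\end{proof}

\section*{Conclusion}

The Horn program of the XXZ bond, taken over all matrix sizes, has the Bethe
energy as its exact value. The lower bound comes from one interpolation
argument with the $R$-matrix, and ground states meet it on every bond. This
proves the predicted entanglement Hamiltonian in both the gapped and the
critical range. Theorem~\ref{thm:transfer} applies to any nearest-neighbor
chain whose ground-state energy is matched by a crossing certificate. The XYZ
chain is the natural next case, and it is left open here.

\appendix

\section{The scalar integrals}\label{app:integrals}

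We verify \eqref{eq:integrals} in the three regimes.

Let $\Delta=\cos\gamma$. For $0<\Re w<\pi$, one has the classical integral
\[
 \cot w=2\int_0^\infty\frac{\sinh((\pi-2w)s)}{\sinh\pi s}\,ds.
\]
Integrate from $w=\gamma$ to $w=\gamma+i\gamma y$ and take real parts:
\[
 \ln m(y)=\int_0^\infty
 \frac{\cosh((\pi-2\gamma)s)\,(1-\cos2\gamma ys)}{s\sinh\pi s}\,ds.
\]
With $x=\gamma s$, this is the first identity. Next,
\[
 \frac{\sinh((\pi-\gamma)s)}{\cosh\gamma s}
 =\sinh((\pi-2\gamma)s)+\cosh((\pi-2\gamma)s)\tanh\gamma s.
\]
So the integral in \eqref{eq:bethe} equals
$\frac12\cot\gamma+\gamma^{-1}\int x\tanh x\,d\mu$, which gives the second identity.

Let $\Delta=1$. The first identity is the real part of Frullani's integral for
$\ln(1+iy)$. The second follows from
$\int_0^\infty e^{-2x}\tanh x\,dx=\ln2-\frac12$.

Let $\Delta=\cosh\lambda$. Then
$m(y)=|1-e^{-2\lambda(1+iy)}|/(1-e^{-2\lambda})$, and expanding the logarithm
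gives the first identity. For the second, sum
\[
 e^{-2n\lambda}\tanh n\lambda=\frac2{1+e^{2n\lambda}}-e^{-2n\lambda}
\]
over $n\ge1$, and use $\sum_{n\ge1}e^{-2n\lambda}=\frac12(\coth\lambda-1)$.

\section{The boost dynamics}\label{app:dynamics}

The couplings in $K_N$ grow linearly. The argument of Lieb and Robinson
\cite{LR72} still applies for short times. Write
$\tau_t^N(x)=e^{itK_N}xe^{-itK_N}$, and assume $h\ne0$.

\begin{lemma}\label{lem:dynamics}
The maps $\tau^N_t$ converge strongly to a strongly continuous automorphism
group $\tau_t$ of $\fA$. Its generator is the closure of the map $\partial_0$
given by $\partial_0x=i[K_N,x]$ for $x$ supported on $[1,N]$.
\end{lemma}

\begin{proof}
Fix $x$ supported on $[1,a]$. For $t\ge0$, let $C_k(t)$ be the supremum of
$\norm{[x,\tau^N_r(y)]}$ over all $N$, all $|r|\le t$, and all $y$ of norm at
most one supported on $[k,\infty)$.

Let $k>a$. Deleting the bond $(k-1)h_{k-1}$ from $K_N$ gives a dynamics under
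which $y$ stays supported on $[k,\infty)$, and so commutes with $x$. The
commutator of the deleted bond with such an operator is supported on
$[k-1,\infty)$ and has norm at most $2(k-1)\norm h$. Duhamel's formula gives
\[
 C_k(t)\le2(k-1)\norm h\int_0^tC_{k-1}(r)\,dr.
\]
Since $C_a\le2\norm x$, iteration yields
$C_k(t)\le2\norm x\binom{k-1}{a-1}(2\norm h\,t)^{k-a}$. At $t_0=1/(4\norm h)$
this is $O(k^{a-1}2^{-k})$.

For $|t|\le t_0$ and $N>a$, a second use of Duhamel's formula gives
\[
 \norm{\tau_t^N(x)-\tau_t^{N-1}(x)}\le t_0N\norm h\,C_N(t_0),
\]
which is summable in $N$. So $\tau^N_t$ converges strongly, uniformly for
$|t|\le t_0$. The group law extends the convergence to all $t$. The limit is a
strongly continuous automorphism group, and its generator $\partial$ extends
$\partial_0$.

The operator $\tau_t^N(x)$ is supported on $[1,N+1]$. For $|t|\le t_0$,
\[
 \partial_0\tau_t^N(x)=\tau_t^N(\partial_0x)+i(N+1)[h_{N+1},\tau_t^N(x)]
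 \longrightarrow\tau_t(\partial_0x),
\]
because $(N+1)C_{N+1}(t_0)\to0$. Thus $\tau_t(x)$ lies in the domain of the
closure $\overline{\partial_0}$. That domain is therefore invariant under
$\tau_t$ for $|t|\le t_0$, and hence for all $t$. A dense invariant subspace of
the domain of a generator is a core, so $\overline{\partial_0}=\partial$.
\end{proof}

\end{document}
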